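\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\me}{\mathrm e}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
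\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diag}{diag}

\title{Eigenvalue distribution of non-Hermitian random matrices\\ with arbitrary mean and variance profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the eigenvalue distribution of $N\times N$ matrices with entries $A_{ij}+\sqrt{S_{ij}}\,\xi_{ij}$, where the deterministic matrices $A$ and $S$ are subject only to $\sum(|A_{ij}|^2+S_{ij})=O(N)$ and $\sum S_{ij}^2=o(N)$. The variables $\xi_{ij}$ have uniformly integrable squares and satisfy a small ball bound, and $\xi_{ij}$ may be correlated with $\xi_{ji}$. The eigenvalue distribution is asymptotically the Brown measure obtained by replacing the $\xi_{ij}$ with circular elements. The profile $S$ need not be dense, irreducible, symmetric or stochastic. For centered matrices we deduce an explicit variational formula, which shows that non-periodic band matrices obey a circular law with a radius that depends on the asymmetry of the band.
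\end{abstract}

\section{Introduction}

Our subject is the global distribution of the eigenvalues in the following model.

\begin{definition}[Inhomogeneous matrix]\label{def}
An \emph{inhomogeneous matrix} is a random matrix $X\in\C^{N\times N}$ with entries $X_{ij}=A_{ij}+\sqrt{S_{ij}}\,\xi_{ij}$, where $A_{ij}\in\C$ and $S_{ij}\geq0$ are deterministic and the following holds for some constants $K\geq1$ and $\gamma\in(0,1]$.
\begin{enumerate}
\item[(i)] The pairs $(\xi_{ij},\xi_{ji})$, $i\leq j$, are independent. We have $\E\xi_{ij}=0$ and $\E|\xi_{ij}|^2=1$, and the family $(|\xi_{ij}|^2)_{i,j,N}$ is uniformly integrable.
\item[(ii)] We have $\sum_{i,j}(|A_{ij}|^2+S_{ij})\leq KN$ and $\sum_{i,j}S_{ij}^2=o(N)$.
\item[(iii)] For $i\neq j$, almost surely $\sup_{u\in\C}\P(|\xi_{ij}-u|\leq t\mid\xi_{ji})\leq Kt^\gamma$ for all $t>0$. For $i=j$ the same bound holds without the conditioning.
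\end{enumerate}
\end{definition}

The second half of (ii) follows from the first if $\max S_{ij}\to0$, at any speed. Condition (iii) holds for independent entries with uniformly bounded densities on $\R$ or on $\C$. It also allows correlations $\sigma_{ij}:=\E\xi_{ij}\xi_{ji}$, as in the elliptic ensembles. We ask for a deterministic approximation of the empirical eigenvalue distribution $\mu_X$.

For $S_{ij}=1/N$ the answer is classical. It includes the circular law and its deformed versions \cite{Sn,TV} and the elliptic law \cite{NO}. Centered matrices with all variances of order $1/N$ were treated in \cite{AEK}. Cook, Hachem, Najim and Renfrew \cite{CHNR} found deterministic equivalents for $A=0$ and $S_{ij}=O(1/N)$. They need an admissibility assumption on $S$, which they derive from a quantitative form of irreducibility. Weakening this assumption and reaching sparse profiles were left there as open problems.

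For sparse profiles the work has centered on the case where $A=0$ and $S$ is doubly stochastic, or nearly so, in which one expects the circular law. It was proved for band matrices of decreasing width in \cite{JJLO,Tik,Han1,Han2}. The result closest to ours is the recent one of Han and Song \cite{HS}. Under a Dini condition on the entries, they prove the circular law for every doubly stochastic $S$ with $\max S_{ij}\to0$. They also treat correlated pairs when $S$ is in addition symmetric.

In the Hermitian setting a general principle is available: a matrix with many small independent entries has the spectral distribution of its \emph{free model}, in which the entries are replaced by free variables \cite{BBvH,BvH}. Theorem \ref{thm} below establishes this principle for the complex eigenvalues of every matrix in Definition \ref{def}. In particular it solves the two problems from \cite{CHNR} for entries satisfying (iii), and it allows any mean $A$ of bounded normalized Hilbert--Schmidt norm. To our knowledge it is new already for centered Gaussian matrices. Discrete entries, which \cite{TV,NO,CHNR} allow, are not covered, and Remark \ref{rem:sharp} shows that they cannot be in this generality.

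The usual proof of such a statement shows that the logarithm is uniformly integrable with respect to the singular values of $X-z$. Here this is false. A strictly upper triangular band matrix of width $o(N)$ is nilpotent, while its periodic version obeys the circular law. The two differ by a matrix of rank $o(N)$, so their shifts have the same limiting singular values. We therefore rescale the rows and columns of $X-z$, in a way that depends on the sample, before regularizing the determinant. The equation for the scaling is unstable, and a direct expansion in the entries of $X$ produces unbounded errors. A related instability is described in \cite{Han1} as the obstacle to a local law.

We overcome this with a cancellation in the spirit of He's work \cite{He} on Wigner matrices of mixed symmetry class. There, a self-consistent equation degenerates as $H$ approaches $\overline H$. He subtracts the left and right resolvent identities, so that only the difference $H-\overline H$ enters the cumulant expansion. The error terms then carry the same small factor as the stability operator. In our problem the corresponding subtraction leaves only a difference $k'Y-Yk''$, where $k',k''$ are diagonal matrices, and this difference governs both the stability operator and the error terms (Lemma \ref{lem:diff}).

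Several other ingredients have earlier sources. Diagonal scalings appear as imaginary gauge transformations in \cite{HN}, and a minimization over them underlies the amoeba formula of \cite{WSW}. The passage from scalings to permanents through stable polynomials is inspired by \cite{Gur,AO}; see \cite{MS} for the relation between such capacities and Fuglede--Kadison determinants. Our row by row estimate follows Barvinok \cite{Bar}. The expansion is organized as a Lindeberg exchange, whose free version is developed in \cite{BM}.

Section \ref{sec:res} contains the statements, Section \ref{sec:pre} the tools, and Section \ref{sec:out} an outline of the argument. Section \ref{sec:main} proves the theorem assuming Lemma \ref{lem:key}, which is derived from the difference identity in Section \ref{sec:key}. The appendices contain a small ball estimate and the proof of Corollary \ref{cor}.

\subsection*{Conventions}
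The dependence on $N$ is usually suppressed. The letters $c,C$ denote positive constants that do not depend on $N$; they may depend on $K$, $\gamma$ and the disc $\mathbb D$ below. A vector is identified with the corresponding diagonal matrix.

\section{Results}\label{sec:res}

We write $e=\{i,j\}$ for an unordered pair of indices, allowing $i=j$. To each pair we attach four standard semicircular elements, all of them free. We denote the whole family by $(\mathsf s_n)$, and the tracial von Neumann algebra it generates by $(\mathcal A,\tau)$. The four elements attached to $e$ yield two circular elements $c_e,c_e'$ of the form $(\mathsf s_n+\ii\mathsf s_{n'})/\sqrt2$. Set $c_{ii}:=c_{\{i,i\}}$ and, for $i<j$,
\begin{equation}\label{free}
\begin{pmatrix}c_{ij}\\c_{ji}^*\end{pmatrix}:=
\begin{pmatrix}1&\sigma_{ij}\\\bar\sigma_{ij}&1\end{pmatrix}^{1/2}
\begin{pmatrix}c_e\\c_e'\end{pmatrix}.
\end{equation}
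The matrix under the root is the covariance matrix of $(\xi_{ij},\bar\xi_{ji})$. The \emph{free model} of $X$ is the matrix
\[
\cX:=\big(A_{ij}+\sqrt{S_{ij}}\,c_{ij}\big)_{i,j}\in\cM:=\mathcal A^{N\times N}.
\]

For a square matrix $Z$ over $\mathcal A$ let $\tr Z:=\sum_i\tau(Z_{ii})$, and for $Z\in\cM$ let
\[
L(Z):=\tr\log Z^*Z\in[-\infty,\infty).
\]
By \cite{Br} there is a unique compactly supported probability measure $\mu_Z$ on $\C$, the \emph{Brown measure}, such that
\begin{equation}\label{brown}
\frac1{2N}L(Z-z)=\int\log|\zeta-z|\,\mu_Z(\dd\zeta)\qquad\text{for all }z\in\C.
\end{equation}
If $Z$ is a complex matrix, then $L(Z)=\log|\det Z|^2$ and $\mu_Z$ is the empirical eigenvalue distribution.

\begin{theorem}\label{thm}
Let $X$ satisfy Definition \ref{def}. For every fixed disc $\mathbb D\subset\C$,
\begin{equation}\label{main}
\frac1N\int_{\mathbb D}\E\big|L(X-z)-L(\cX-z)\big|\,\dd^2z\longrightarrow0
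\end{equation}
as $N\to\infty$. Consequently $\int f\,\dd\mu_X-\int f\,\dd\mu_{\cX}\to0$ in probability for every fixed bounded continuous function $f$.
\end{theorem}

\begin{remark}
The measure $\mu_\cX$ is deterministic and depends only on $A$, $S$ and $(\sigma_{ij})$. It can be computed from the $2N\times2N$ matrix Dyson equation \eqref{mde} for the Hermitization of $\cX-z$. If $M(z,\eta)$ denotes the solution given there, then
\[
\frac1{2N}L(\cX-z)=\int_0^\infty\Big(\frac1{1+\eta}-\frac1{2N}\im\tr M(z,\eta)\Big)\dd\eta.
\]
The triangular example of the introduction shows that the integral cannot be exchanged with the limit $N\to\infty$.
\end{remark}

\begin{remark}\label{rem:sharp}
The assumption $\sum S_{ij}^2=o(N)$ cannot be replaced by $O(N)$. For $A=0$, $S=I$ and i.i.d.\ entries, $\mu_X$ converges to the law of $\xi_{11}$.

Atoms also have to be excluded. Suppose that $\xi_{N1}$ has a fixed law with an atom at $a$. Take $A_{i,i+1}=1$, $A_{N1}=-a$ and $S_{N1}=1$, and let all other entries of $A$ and $S$ vanish. The eigenvalues are the $N$-th roots of $\xi_{N1}-a$. Thus $\mu_X=\delta_0$ with probability $\P(\xi_{N1}=a)$, and otherwise $\mu_X$ approaches the uniform measure on the unit circle. No deterministic approximation exists.
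\end{remark}

For centered matrices the answer is explicit. For $t\geq0$ and $z\neq0$ define
\[
\Psi(t,z):=\begin{cases}\log t-1+|z|^2/t&\text{if }t>|z|^2,\\ \log|z|^2&\text{if }t\leq|z|^2.\end{cases}
\]
This is twice the logarithmic potential of the uniform probability measure on the centered disc of radius $\sqrt t$.

\begin{corollary}\label{cor}
Let $X$ satisfy Definition \ref{def} with $A=0$ and $\sigma_{ij}=0$ for $i\neq j$.
\begin{enumerate}
\item[(i)] In \eqref{main} we have, for $z\neq0$,
\begin{equation}\label{var}
L(\cX-z)=\inf_{p\in(0,\infty)^N}\sum_i\Psi\Big(\frac{(Sp)_i}{p_i},z\Big).
\end{equation}
\item[(ii)] Let $S_{ij}=\pi_{j-i}$, where $\pi$ is a probability measure on $\mathbb Z$ supported in $[-w,w]$, with $w=o(N)$ and $\max_m\pi_m\to0$. Suppose that
\[
r_N^2:=\inf_{\beta\in\R}\sum_m\pi_m\me^{\beta m}\longrightarrow r^2.
\]
Then $\mu_X$ converges weakly in probability to the uniform measure on the centered disc of radius $r$, which is $\delta_0$ if $r=0$.
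\end{enumerate}
\end{corollary}

\begin{remark}
The function $\Psi$ is convex and nondecreasing in $\log t$. If $S$ is doubly stochastic, then $\sum_i\log((Sp)_i/p_i)\geq0$ by Jensen's inequality. Hence constant $p$ is optimal in \eqref{var}, and we recover the circular law of \cite{HS} for our class of entries. In particular the periodic version of the matrix in (ii) has radius $1$. The non-periodic matrix has $r<1$ if, for example, $\pi$ is uniform on $[-w/2,w]\cap\mathbb Z$.
\end{remark}

\section{Preliminaries}\label{sec:pre}

For matrices over $\mathcal A$ we denote the operator norm by $\|Z\|$, we set $\|Z\|_2^2:=\tr Z^*Z$, and we apply $\tau$ entrywise. The Hermitization of $Z\in\cM$ is
\[
H(Z):=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}.
\]

\begin{lemma}\label{lem:free}
Let $H=H_0+\sum_n\Gamma_n\mathsf s_n$, where $H_0$ and $\Gamma_n$ are complex Hermitian matrices. For $\eta>0$ let $G:=(H-\ii\eta)^{-1}$ and $M:=\tau(G)$. Then
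\begin{equation}\label{mde}
M=\Big(H_0-\ii\eta-\sum_n\Gamma_nM\Gamma_n\Big)^{-1},
\end{equation}
and each entry of $G$ satisfies
\begin{equation}\label{variance}
\|G_{ab}-M_{ab}\|_2^2=\sum_n\|(G\Gamma_nM)_{ab}\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{mde} is standard; see \cite{HT}. For \eqref{variance}, a form of the free Poincar\'e inequality, realize $\mathsf s_n$ as the sum of the left creation and annihilation operators on the full Fock space. Let $\Omega$ be the vacuum, $P_\Omega$ the projection onto it, and $\mathsf r_n$ the right creation operators. Then $\sum_n\mathsf r_n\mathsf r_n^*=1-P_\Omega$, so the left side of \eqref{variance} equals $\sum_n\|\mathsf r_n^*G_{ab}\Omega\|^2$. Since $[\mathsf r_n^*,\mathsf s_{n'}]=\delta_{nn'}P_\Omega$, we have $[\mathsf r_n^*,G]=-G\Gamma_nP_\Omega G$. Together with $\mathsf r_n^*\Omega=0$ this gives $\mathsf r_n^*G_{ab}\Omega=-(G\Gamma_nM)_{ab}\Omega$.
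\end{proof}

A real polynomial is called \emph{stable} if it does not vanish when all its variables have positive imaginary part. It is \emph{multi-affine} if it has degree at most one in each variable.

\begin{lemma}[\cite{LS}, \cite{Bra}]\label{lem:stable}
Let $p$ be a stable multi-affine polynomial, and let $k\neq l$. For every $t\geq0$ the polynomial $(1-t\partial_k\partial_l)p$ is stable or zero. Moreover $\partial_kp\,\partial_lp\geq p\,\partial_k\partial_lp$ at every real point.
\end{lemma}

The next estimate is proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:ball}
Let $\zeta_1,\dots,\zeta_N$ be independent complex random variables with $\sup_u\P(|\zeta_j-u|\leq t)\leq Kt^\gamma$ for all $t>0$. Let $s:=\gamma/8$. Then $\E|\sum_jb_j\zeta_j-u|^{-2s}\leq C$ for all unit vectors $b\in\C^N$ and all $u\in\C$.
\end{lemma}

A \emph{scaling} is a vector $h=(x,y)\in\R^N\times\R^N$. It acts on a matrix $Y\in\cM$, and on a variance profile $\Sigma\in[0,\infty)^{N\times N}$ such as $S$, by
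\[
\tilde Y:=\me^xY\me^{-y},\qquad\tilde\Sigma_{ij}:=\me^{2(x_i-y_j)}\Sigma_{ij}.
\]
We set
\[
V:=(1+\tilde Y\tilde Y^*)^{-1},\qquad U:=(1+\tilde Y^*\tilde Y)^{-1},\qquad G:=(H(\tilde Y)-\ii)^{-1}.
\]
Note that $V\tilde Y=\tilde YU$ and $GG^*=G^*G=\diag(V,U)$. From now on, for a $2N\times2N$ matrix such as $G$, the symbol $G_{ij}$ denotes the $2\times2$ block with rows $i,i+N$ and columns $j,j+N$. Finally we define
\[
F(Y,h):=\tr\log(1+\tilde Y^*\tilde Y)+2\sum_i(y_i-x_i),\qquad P_\Sigma(h):=\sum_{i,j}\tilde\Sigma_{ij}.
\]

\begin{lemma}\label{lem:F}
For $Y,Y'\in\cM$ we have $\inf_hF(Y,h)=L(Y)$, as well as
\begin{equation}\label{lip}
|F(Y,h)-F(Y',h)|\leq\sqrt N\,\|\tilde Y-\tilde Y'\|_2
\end{equation}
and
\begin{equation}\label{grad}
\partial_{x_i}F=-2\tau(V_{ii})\in[-2,0],\qquad\partial_{y_j}F=2\tau(U_{jj})\in[0,2].
\end{equation}
\end{lemma}

\begin{proof}
The Fuglede--Kadison determinant is multiplicative \cite{FK}, so $F(Y,h)\geq L(\tilde Y)+2\sum_i(y_i-x_i)=L(Y)$. For $x_i=t$ and $y=0$ we have $F=\tr\log(\me^{-2t}+Y^*Y)$, which decreases to $L(Y)$ as $t\to\infty$. The derivative of $\tr\log(1+\tilde Y^*\tilde Y)$ when $\tilde Y$ moves in a direction $E$ is $2\re\tr(\tilde Y^*VE)$. Since $\|\tilde Y^*V\|\leq1/2$, we get \eqref{lip}. The resolvent identities $\tilde Y\tilde Y^*V=1-V$ and $\tilde Y^*V\tilde Y=1-U$ give \eqref{grad}.
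\end{proof}

\section{Outline of the proof}\label{sec:out}

The usual regularization $\tr\log(\eta^2+Y^*Y)$ of $L(Y)$ is the value of $F$ at a constant scaling. We use instead
\[
\Phi(Y)=\inf_h\big(F(Y,h)+\kappa P_\Sigma(h)\big),
\]
where $\kappa$ is a small constant and $\Sigma$ equals $S$ apart from a correction at the large entries. The first step is to show that $\Phi-L=O(\kappa^cN)$ on average, both for $X-z$ and for $\cX-z$. This is the only place where Definition \ref{def} (iii) is used. The second step is to compare $\Phi(X-z)$ with $\Phi(\cX-z)$ at fixed $\kappa$, by expanding to second order in each pair of entries.

The difficulty in the second step is that the minimizer $h$ depends on the entries. If $Y$ moves in a direction $W$, then the velocity $\dot h$ of the minimizer solves a linear equation, whose stability operator $\cL$ is the Hessian in $h$. No useful lower bound on $\cL$ is available. For a band matrix of width $w$, slowly varying scalings already produce eigenvalues of order $(w/N)^2$.

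By \eqref{grad}, the source term of this equation in a direction $k=(k',k'')$ is a variation of $\tr(k''U)-\tr(k'V)$. Estimating the two traces separately is useless. In their difference, $k$ appears only through $D_k=k'\tilde Y-\tilde Yk''$, and the equation becomes
\[
\cL(\dot h,k)=-\langle\tilde W,D_k\rangle,\qquad\text{where}\quad\cL(k,k)\geq\langle D_k,D_k\rangle
\]
for a suitable inner product. The source is therefore small whenever $\cL$ is. It follows that the Green function has a bounded derivative even when $\dot h$ is huge. Moreover the new second order term caused by $\dot h$ is a bounded quadratic form in $\tilde W$ of rank at most $2N$. Its sum over all entries is $o(N)$ provided that $\sum\tilde S_{ij}^2=o(N)$. This last property is inherited from $S$ through an entropy bound for the minimizer, valid on average over $z$.

\section{Proof of the main result}\label{sec:main}

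Let $z$ be uniformly distributed on $\mathbb D$ and independent of all other variables. From now on $\E$ includes the average over $z$. By \eqref{brown}, $L(X-z)$ and $L(\cX-z)$ are almost surely finite. Fix $\kappa\in(0,1)$ and a large $T$. Call a pair $\{i,j\}$ \emph{large} if $\max(|\xi_{ij}|,|\xi_{ji}|)>T$, and define
\begin{equation}\label{Sigma}
\Sigma_{ij}:=S_{ij}\big(1+|\xi_{ij}|^2\mathbf 1(\{i,j\}\text{ is large})\big),\qquad
\Phi(Y):=\inf_h\big(F(Y,h)+\kappa P_\Sigma(h)\big).
\end{equation}
Lemma \ref{lem:F} shows that $\Phi\geq L$.

\begin{proposition}\label{prop}
Let $X$ satisfy Definition \ref{def}.
\begin{enumerate}
\item[(i)] For $Y=X-z$ and for $Y=\cX-z$ we have $\E[\Phi(Y)-L(Y)]\leq C\kappa^cN$, where $c,C$ do not depend on $\kappa$ or $T$.
\item[(ii)] For fixed $\kappa$,
\[
\lim_{T\to\infty}\limsup_{N\to\infty}\frac1N\E|\Phi(X-z)-\Phi(\cX-z)|=0.
\]
\end{enumerate}
\end{proposition}

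Letting $N\to\infty$, then $T\to\infty$, and then $\kappa\to0$, we obtain \eqref{main}. For $f\in C_c^\infty(\C)$, \eqref{brown} gives $\int f\,\dd\mu_Z=\frac1{4\pi N}\int\Delta f(z)L(Z-z)\,\dd^2z$, so the second claim of Theorem \ref{thm} holds for such $f$. Schur's inequality gives $\E\int|\zeta|^2\mu_X(\dd\zeta)\leq\E\|X\|_2^2/N\leq K$. Testing against smooth cutoff functions, we see that the measures $\mu_\cX$ are tight as well, and the claim extends to bounded continuous $f$. It remains to prove the proposition.

\subsection{Proof of Proposition \ref{prop} (i)}

Both cases rest on the following deterministic lemma.

\begin{lemma}\label{lem:pen}
Let $\Sigma$ be any nonnegative matrix, let $\varepsilon>0$, and let $f\in C^1(\R^{2N})$ be bounded below. Suppose that $\alpha_i:=-\frac12\partial_{x_i}f$ and $\beta_j:=\frac12\partial_{y_j}f$ take values in $[0,1]$, and that for all $h$
\begin{equation}\label{hyp}
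\sum_{i,j}\tilde\Sigma_{ij}\alpha_i\beta_j\leq N/\varepsilon.
\end{equation}
Then $\inf(f+\kappa P_\Sigma)\leq\inf f+4(\kappa/\varepsilon)^{1/3}N$ for all $\kappa>0$.
\end{lemma}

\begin{proof}
Let $m(\kappa):=\inf(f+\kappa P_\Sigma)$. By Ekeland's principle there is a minimizing sequence along which the gradient tends to zero. Let $\rho_i$ and $\rho_j'$ be the row and column sums of $\kappa\tilde\Sigma$. Along the sequence we have $\rho_i=\alpha_i+o(1)$ and $\rho_j'=\beta_j+o(1)$. H\"older's inequality, with sums over the support of $\Sigma$, gives
\[
(\kappa P_\Sigma)^3\leq\Big(\sum\kappa\tilde\Sigma_{ij}\rho_i\rho_j'\Big)\Big(\sum\frac{\kappa\tilde\Sigma_{ij}}{\rho_i}\Big)\Big(\sum\frac{\kappa\tilde\Sigma_{ij}}{\rho_j'}\Big)\leq\frac{\kappa N^3}{\varepsilon}+o(1).
\]
Evaluating $f+2\kappa P_\Sigma$ along the same sequence, we get $m(2\kappa)\leq m(\kappa)+(\kappa/\varepsilon)^{1/3}N$. Apply this at $2^{-n}\kappa$ and sum over $n\geq1$. The claim follows because $m(2^{-n}\kappa)\to\inf f$ and $\sum_{n\geq1}2^{-n/3}<4$.
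\end{proof}

Consider first $Y=\cX-z$. For a given $h$, apply Lemma \ref{lem:free} to $H(\tilde Y)$ with $\eta=1$. We have $\im M=\diag(\tau(V),\tau(U))$. By \eqref{grad}, the diagonal entries of this matrix are the numbers $\alpha_i,\beta_j$ associated with $f=F(Y,\cdot)$. Since $\tau(c_{ij}c_{kl}^*)=\delta_{ik}\delta_{jl}$,
\[
\Theta:=1+\sum_n\Gamma_n(\im M)\Gamma_n=\diag(1+\tilde S\beta,\,1+\tilde S^{\mathsf T}\alpha).
\]
By \eqref{mde} we can write $M=\Theta^{-1/2}(H'-\ii)^{-1}\Theta^{-1/2}$ with $H'$ Hermitian. Hence $\im M\leq\Theta^{-1}$, so that $\alpha_i(\tilde S\beta)_i\leq1$. This is \eqref{hyp} for the profile $S$ with $\varepsilon=1$. As $\E\Sigma_{ij}\leq2S_{ij}$, Lemma \ref{lem:pen} yields
\[
\E[\Phi(Y)\mid z]\leq\inf_h\big(F(Y,h)+2\kappa P_S(h)\big)\leq L(Y)+4(2\kappa)^{1/3}N,
\]
which is the claim for the free model.

For a complex matrix, $F$ need not satisfy \eqref{hyp}, so we replace it by a larger function which does. Below, $I,J$ range over subsets of $\{1,\dots,N\}$ of equal size. Empty determinants and permanents equal $1$.

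\begin{lemma}\label{lem:per}
For every invertible $Y\in\C^{N\times N}$ and every $\varepsilon>0$,
\[
\Phi(Y)\leq\log\sum_{I,J}\varepsilon^{|I|}\per(\Sigma_{I,J})\,|\det Y_{I^c,J^c}|^2+4(\kappa/\varepsilon)^{1/3}N.
\]
\end{lemma}

\begin{proof}
Put $a_i=\me^{-2x_i}$ and $b_j=\me^{2y_j}$. By the Cauchy--Binet formula, $\me^{F(Y,h)}$ equals
\[
\cD(a,b):=\sum_{I,J}|\det Y_{I^c,J^c}|^2\prod_{i\in I}a_i\prod_{j\in J}b_j,
\qquad\text{and}\qquad
\cD(a,-b)=(-1)^N\det\begin{pmatrix}a&Y\\Y^*&b\end{pmatrix}.
\]
The last polynomial is stable, since a matrix with positive definite imaginary part is invertible. Define
\[
\cD_\varepsilon:=\prod_{i,j}(1+\varepsilon\Sigma_{ij}\partial_{a_i}\partial_{b_j})\cD=\exp\Big(\varepsilon\sum_{i,j}\Sigma_{ij}\partial_{a_i}\partial_{b_j}\Big)\cD,
\]
where the equality holds because $\cD$ is multi-affine. This polynomial has nonnegative coefficients, is multi-affine in $(a,b)$, and has degree at most $N$ in $\varepsilon$. By Lemma \ref{lem:stable}, $\cD_\varepsilon(a,-b)$ is stable, and therefore
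\[
\partial_{a_i}\cD_\varepsilon\,\partial_{b_j}\cD_\varepsilon\leq\cD_\varepsilon\,\partial_{a_i}\partial_{b_j}\cD_\varepsilon.
\]
For $f:=\log\cD_\varepsilon\geq F(Y,\cdot)$, the numbers $\alpha_i=a_i\partial_{a_i}f$ and $\beta_j=b_j\partial_{b_j}f$ lie in $[0,1]$. Since $\tilde\Sigma_{ij}=\Sigma_{ij}/(a_ib_j)$,
\[
\sum_{i,j}\tilde\Sigma_{ij}\alpha_i\beta_j\leq\frac{\sum_{i,j}\Sigma_{ij}\partial_{a_i}\partial_{b_j}\cD_\varepsilon}{\cD_\varepsilon}=\partial_\varepsilon\log\cD_\varepsilon\leq\frac N\varepsilon.
\]
Lemma \ref{lem:pen} applies, and $\inf f=\log\cD_\varepsilon(0,0)$ is the logarithm in the statement.
\end{proof}

Now let $Y=X-z$, and define
\[
Z_I:=\sum_J\per(S_{I,J})\,|\det Y_{I^c,J^c}|^2,\qquad\text{so that}\quad Z_\emptyset=|\det Y|^2.
\]
Replace the rows $i\in I$ of $Y$ by rows of independent centered complex Gaussians with variances $S_{ij}$. By the Laplace expansion, $Z_I$ is the Gaussian average of the squared modulus of the resulting determinant.

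Let $i\notin I$, and let $\mathcal G_i$ be generated by $z$ and the $\xi_{kl}$ with $k\neq i$. The Gaussian representation shows that $Z_I$ is a nonnegative Hermitian form in the $i$-th row of $Y$, and that
\[
Z_I=\sum_l\Big|\sum_jb_{lj}Y_{ij}\Big|^2,\qquad Z_{I\cup\{i\}}=\sum_ln_l^2,\qquad n_l^2:=\sum_j|b_{lj}|^2S_{ij},
\]
with $\mathcal G_i$-measurable coefficients $b_{lj}$. Given $\mathcal G_i$, the variables $(\xi_{ij})_j$ are independent and satisfy the assumption of Lemma \ref{lem:ball}. We drop the terms with $n_l=0$ and apply Jensen's inequality to $t\mapsto t^{-s}$ with weights $n_l^2/Z_{I\cup\{i\}}$. This gives $\E[Z_I^{-s}\mid\mathcal G_i]\leq CZ_{I\cup\{i\}}^{-s}$. Since $Z_{I'}$ is $\mathcal G_i$-measurable whenever $i\in I'$, adding the elements of $I$ one at a time yields
\begin{equation}\label{rows}
\E(Z_I/Z_\emptyset)^s\leq C^{|I|}.
\end{equation}

Next we compare $\per\Sigma_{I,J}$ with $\per S_{I,J}$ for $|I|=k$. Write $\Sigma=\Sigma^++\Sigma^-$, where $\Sigma^+$ consists of the entries with $i\leq j$. Then $\per\Sigma_{I,J}$ is a sum of at most $4^k$ products $\per\Sigma^+_{I_1,J_1}\per\Sigma^-_{I\setminus I_1,J\setminus J_1}$. Each of $\Sigma^\pm$ has independent entries, so the product of the expectations of the two factors is at most $2^k\per S_{I,J}$. By the Cauchy--Schwarz inequality,
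\begin{equation}\label{pers}
\E(\per\Sigma_{I,J})^{1/2}\leq6^k(\per S_{I,J})^{1/2}.
\end{equation}

Let $\Upsilon$ be the sum in Lemma \ref{lem:per} divided by $|\det Y|^2$. Its terms with $\per S_{I,J}=0$ vanish. The others are at most $\varepsilon^k(\per\Sigma_{I,J}/\per S_{I,J})(Z_I/Z_\emptyset)$. From \eqref{rows}, \eqref{pers} and the Cauchy--Schwarz inequality we get
\[
\E\Upsilon^{s/2}\leq\sum_k\binom Nk^2(C\varepsilon^{s/2})^k\leq(1+C\varepsilon^{s/4})^{2N}.
\]
Hence $\E\log\Upsilon\leq C\varepsilon^{s/4}N$. Lemma \ref{lem:per} with $\varepsilon=\kappa^{1/2}$ concludes the proof of (i).

\subsection{Proof of Proposition \ref{prop} (ii)}

To make the infimum in \eqref{Sigma} attained, we take $\lambda\in(0,1]$ and set
\[
\mathcal R(h):=\sum_i(\me^{x_i}-1-x_i)+\sum_j(\me^{-y_j}-1+y_j),\qquad
\Phi_\lambda(Y):=\inf_h\big(F(Y,h)+\kappa P_\Sigma(h)+\lambda\mathcal R(h)\big).
\]
As $\lambda\downarrow0$ we have $\Phi_\lambda\downarrow\Phi$. By Fatou's lemma it suffices to prove (ii) for $\Phi_\lambda$, uniformly in $\lambda$.

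We shall interpolate through matrices of the form
\begin{equation}\label{form}
Y=Y_0+\sum_e\theta_eW_e,\qquad Y_0\in\C^{N\times N},\quad\theta_e\in[0,1].
\end{equation}
Here $W_e$, for $e=\{i,j\}$, is supported on the positions $(i,j)$ and $(j,i)$. Its entries are complex numbers or linear combinations of the semicircular elements attached to $e$, and $\|(W_e)_{kl}\|\leq C_0\sqrt{S_{kl}}$. We write $Y^{(e)}:=Y-\theta_eW_e$.

The next lemma is deterministic and holds for any $\Sigma$ with $\Sigma_{ij}\geq S_{ij}$.

\begin{lemma}\label{lem:key}
For every $Y\in\cM$ the infimum defining $\Phi_\lambda(Y)$ is attained at a unique point $h(Y)$. Unless stated otherwise, scaled quantities are taken at this point.
\begin{enumerate}
\item[(i)] The row and column sums of $\tilde\Sigma$ are at most $2/\kappa$. For $R>1$,
\begin{equation}\label{entropy}
\sum_{i,j}\tilde\Sigma_{ij}\mathbf 1(\tilde\Sigma_{ij}>R\Sigma_{ij})\leq\frac{\Lambda(Y)}{\kappa\log R},\qquad\Lambda(Y):=\|Y\|_2^2-L(Y)+\sum_{i,j}\Sigma_{ij}.
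\end{equation}
\item[(ii)] Let $Y$ be as in \eqref{form}, and put $\omega_e^2:=\tilde S_{ij}+\tilde S_{ji}$ and $\nu:=N^{-1}\sum_{i,j}\tilde S_{ij}^2$. There are measurable functions $\cE_e\geq0$ of $(\Sigma,Y_0,\theta,W)$ with
\begin{equation}\label{errors}
\sum_e\cE_e\leq CN\nu^{1/4}
\end{equation}
such that $\Delta_e:=\Phi_\lambda(Y)-\Phi_\lambda(Y^{(e)})$ satisfies $\Delta_e^2\leq C\int_0^1\omega_e(u)^2\,\dd u$ and
\begin{multline}\label{expansion}
\Delta_e=\theta_e\re\tr(GH_e)-\theta_e^2\mathbf 1(i\neq j)\re\tr\big(\tau(G_{ii})(H_e)_{ij}\tau(G_{jj})(H_e)_{ji}\big)\\
+O\Big(\cE_e(0)+\int_0^1\cE_e(u)\,\dd u\Big).
\end{multline}
Here the argument $u$ means that $\theta_e$ is replaced by $u$. In \eqref{expansion}, $G$ and $H_e:=H(\tilde W_e)$ are computed from $Y^{(e)}$ and $h(Y^{(e)})$. The constants depend only on $\kappa$ and $C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The proof occupies Section \ref{sec:key}.
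\end{proof}

We first record two consequences of part (i). All matrices below have the form $Y=Z-z$, where $Z$ is independent of $z$ and $\E\|Z\|_2^2\leq4KN$. The average of $\log|\zeta-z|$ over $z\in\mathbb D$ is bounded below uniformly in $\zeta$, so \eqref{brown} gives $\E\Lambda(Y)\leq CN$. Splitting the entries as in \eqref{entropy}, we obtain
\begin{equation}\label{thin}
\E\nu\leq\frac{R^2}N\sum_{i,j}S_{ij}^2+\frac C{\kappa^2\log R}.
\end{equation}
As $R$ is arbitrary, Definition \ref{def} (ii) shows that $\E\nu\to0$, uniformly over these matrices and in $\lambda$.

Next let $Y,Y'$ be two such matrices with $\|Y_{ij}-Y_{ij}'\|_2^2\leq C_1\Sigma_{ij}$ for all $i,j$. Using $h(Y)$ as a trial scaling for $Y'$, we get from \eqref{lip} and \eqref{entropy}
\[
\Phi_\lambda(Y')-\Phi_\lambda(Y)\leq\sqrt N\Big(R\|Y-Y'\|_2^2+\frac{C_1\Lambda(Y)}{\kappa\log R}\Big)^{1/2}.
\]
The same holds with $Y$ and $Y'$ exchanged. Therefore, for every $R>1$,
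\begin{equation}\label{cont}
\frac1N\E|\Phi_\lambda(Y')-\Phi_\lambda(Y)|\leq2\Big(\frac RN\E\|Y-Y'\|_2^2+\frac{CC_1}{\kappa\log R}\Big)^{1/2}.
\end{equation}

\paragraph{Truncation.}
Let $\cF$ be generated by $z$, the set of large pairs, and the values of $\xi$ on these pairs. Then $\Sigma$ is $\cF$-measurable. Set
\[
\xi_{ij}':=\xi_{ij}-\E[\xi_{ij}\mid\cF],\qquad X':=A+(\sqrt{S_{ij}}\,\xi_{ij}').
\]
Given $\cF$, the pairs of $\xi'$ are independent and centered. They vanish on the large pairs, and $|\xi_{ij}'|\leq2T$. Define $c_{ij}'$ by \eqref{free}, using the conditional covariance matrix of $(\xi_{ij}',\bar\xi_{ji}')$. Let $c_{ii}'$ be $c_{ii}$ times the conditional standard deviation of $\xi_{ii}'$, and let $\cX':=A+(\sqrt{S_{ij}}\,c_{ij}')$.

Write $o_T(1)$ for quantities that tend to zero as $T\to\infty$, uniformly in $i,j,N,\lambda$. A pair is large with probability at most $2/T^2$. By uniform integrability, $\E|\xi_{ij}|^2\mathbf 1(\{i,j\}\text{ is large})=o_T(1)$. Hence, on a pair that is not large, the conditional means and covariances differ from the unconditional ones by $o_T(1)$. On such a pair we thus have $|\xi_{ij}-\xi_{ij}'|=o_T(1)$ and, by continuity of the matrix square root, $\|c_{ij}-c_{ij}'\|_2=o_T(1)$. It follows that
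\[
\E\|X-X'\|_2^2+\E\|\cX-\cX'\|_2^2=o_T(1)N,
\]
and that \eqref{cont} applies to both differences with $C_1=1$ when $T$ is large. We conclude that
\begin{equation}\label{trunc}
\E|\Phi_\lambda(X-z)-\Phi_\lambda(X'-z)|+\E|\Phi_\lambda(\cX-z)-\Phi_\lambda(\cX'-z)|=o_T(1)N.
\end{equation}
It remains to prove, for fixed $T$, that
\begin{equation}\label{goal}
\E|\Phi_\lambda(X'-z)-\Phi_\lambda(\cX'-z)|=o(N).
\end{equation}
In the rest of this section, constants may depend on $\kappa$ and $T$.

\paragraph{Interpolation.}
Fix $\delta\in(0,1/4)$ and let $t\in[\delta,1-\delta]$. For each pair take two further independent variables. The first is $b_e\in\{0,1\}$ with $\P(b_e=1)=t$. The second is $\theta_e$, which equals $0$ with probability $\delta$, is uniform on $[0,1]$ with probability $\delta$, and equals $1$ otherwise. Its purpose is to let us evaluate all error terms at the same matrix, as \eqref{errors} requires.

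Let $W_e$ be the restriction to the pair $e$ of $X'-A$ if $b_e=1$, and of $\cX'-A$ if $b_e=0$. Then
\[
Y_t:=A-z+\sum_e\theta_eW_e
\]
has the form \eqref{form}, with $C_0$ depending only on $T$. An entry of $Y_{1-\delta}$ differs from that of $X'-z$ with probability at most $3\delta$, and by at most $C\sqrt{S_{ij}}$. The same holds for $Y_\delta$ and $\cX'-z$. Thus \eqref{cont} with $R=\delta^{-1/2}$ gives
\begin{equation}\label{ends}
\E|\Phi_\lambda(Y_{1-\delta})-\Phi_\lambda(X'-z)|+\E|\Phi_\lambda(Y_\delta)-\Phi_\lambda(\cX'-z)|\leq CN|\log\delta|^{-1/2}.
\end{equation}

Let $\chi(u):=\sqrt{N+u^2}$, so that $|\chi'|\leq1$ and $|\chi''|\leq N^{-1/2}$. Define
\[
\Xi(t):=\E\chi\big(\Phi_\lambda(Y_t)-\Phi_\lambda(\cX'-z)\big).
\]
This is a polynomial in $t$. With $a_e:=\Phi_\lambda(Y_t^{(e)})-\Phi_\lambda(\cX'-z)$ we have
\begin{equation}\label{derivative}
\Xi'(t)=\sum_e\Big(\E[\chi(a_e+\Delta_e)\mid b_e=1]-\E[\chi(a_e+\Delta_e)\mid b_e=0]\Big).
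\end{equation}
We write $\chi(a_e+\Delta_e)=\chi(a_e)+\chi'(a_e)\Delta_e+O(N^{-1/2}\Delta_e^2)$ and insert \eqref{expansion}. Condition on $\cF$, on $\theta_e$, and on all variables attached to the other pairs. This fixes $a_e$, $h(Y_t^{(e)})$ and the matrix $G$ in \eqref{expansion}.

If $b_e=1$, the first term of \eqref{expansion} has conditional mean zero. If $b_e=0$ it vanishes, because the entries of $W_e$ are centered and free from those of $G$. In the second term, abbreviating $W=W_e$, we have
\[
(H_e)_{ij}=\begin{pmatrix}0&\tilde W_{ij}\\(\tilde W_{ji})^*&0\end{pmatrix},\qquad(H_e)_{ji}=((H_e)_{ij})^*.
\]
So this term is a fixed real linear function of the $2\times2$ matrix $\tau(\zeta\zeta^*)$, where $\zeta$ is the column with entries $W_{ij}$ and $(W_{ji})^*$, and $i<j$. By the definition of $\cX'$, its conditional mean is the same for both values of $b_e$.

Only the error terms therefore remain in \eqref{derivative}, and
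\begin{align*}
|\Xi'(t)|&\leq C\sum_e\sum_{b=0,1}\E\Big[\cE_e(0)+\int_0^1\big(\cE_e(u)+N^{-1/2}\omega_e(u)^2\big)\dd u\Bigm|b_e=b\Big]\\
&\leq\frac C{\delta^2}\,\E\sum_e\big(\cE_e+N^{-1/2}\omega_e^2\big)\leq\frac C{\delta^2}\big(N(\E\nu)^{1/4}+\sqrt N\big).
\end{align*}
The second step uses $\P(b_e=b)\geq\delta$ and the law of $\theta_e$. The third uses \eqref{errors} and Lemma \ref{lem:key} (i). By \eqref{thin} we get $\Xi(1-\delta)\leq\Xi(\delta)+o(N)$. Since $|u|\leq\chi(u)\leq|u|+\sqrt N$, it follows from \eqref{ends} that the left side of \eqref{goal} is at most $CN|\log\delta|^{-1/2}+o(N)$. Letting $\delta\to0$ proves \eqref{goal}, and together with \eqref{trunc} this proves (ii).

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

For $k=(k',k'')\in\R^N\times\R^N$, let $\partial_k$ denote the derivative in $h$ in the direction $k$, and set
\[
D_k:=k'\tilde Y-\tilde Yk'',\qquad\langle E,E'\rangle:=\re\tr(VEUE'^*).
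\]
The bracket is a real inner product on $\cM$. Since $0<U,V\leq1$, it satisfies
\begin{equation}\label{inner}
\|VEU\|_2^2\leq\langle E,E\rangle\leq\|E\|_2^2.
\end{equation}
The following identity plays the role of the subtraction of resolvent identities in \cite{He}.

\begin{lemma}\label{lem:diff}
For all $Y,W\in\cM$ and $h,k,l\in\R^{2N}$,
\[
\frac\dd{\dd u}\Big|_{u=0}\partial_kF(Y+uW,h)=4\langle\tilde W,D_k\rangle,\qquad\partial_l\partial_kF(Y,h)=4\langle D_l,D_k\rangle.
\]
In particular $F(Y,\cdot)$ is convex.
\end{lemma}

\begin{proof}
By \eqref{grad}, $\partial_kF=2\tr(k''U)-2\tr(k'V)$. Let $\tilde Y$ move with velocity $E$. Then $\dot V=-V(E\tilde Y^*+\tilde YE^*)V$ and $\dot U=-U(E^*\tilde Y+\tilde Y^*E)U$. Using $V\tilde Y=\tilde YU$ we find
\[
\tr(k'\dot V)=-2\re\tr(V\,k'\tilde Y\,UE^*),\qquad\tr(k''\dot U)=-2\re\tr(V\,\tilde Yk''\,UE^*).
\]
The resolvents occupy the same positions in both traces. Subtracting, we see that $\partial_kF$ has derivative $4\langle E,D_k\rangle$. The two claims are the cases $E=\tilde W$ and $E=D_l$.
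\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key} (i)]
Let $\mathcal J:=F+\kappa P_\Sigma+\lambda\mathcal R$. By \eqref{grad},
\[
F(Y,h)\geq F(Y,0)-2\sum_i\max(x_i,0)-2\sum_j\max(-y_j,0),
\]
so $\mathcal J\to\infty$ as $|h|\to\infty$. The functions $F$ and $P_\Sigma$ are convex in $h$, and $\mathcal R$ has a positive definite Hessian. Hence there is a unique minimizer. By the implicit function theorem it depends smoothly on $Y$ and $\Sigma$.

The equation $\partial_{x_i}\mathcal J=0$ reads
\[
2\kappa\sum_j\tilde\Sigma_{ij}=2\tau(V_{ii})+\lambda(1-\me^{x_i})\leq3.
\]
This bounds the row sums, and $\partial_{y_j}\mathcal J=0$ bounds the column sums in the same way.

At $h=h(Y)$ the convex function $F+\lambda\mathcal R$ has gradient $-\kappa\nabla P_\Sigma$. Comparing its values at $0$ and at $h$, we get
\[
\|Y\|_2^2\geq F(Y,0)\geq F(Y,h)+\lambda\mathcal R(h)+\kappa\,h\cdot\nabla P_\Sigma(h)\geq L(Y)+\kappa\sum\tilde\Sigma_{ij}\log\frac{\tilde\Sigma_{ij}}{\Sigma_{ij}},
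\]
where the sum is over the support of $\Sigma$. Each term of the sum is at least $-\Sigma_{ij}$, and \eqref{entropy} follows.
\end{proof}

Next we describe how the minimizer responds to a change of the matrix.

\begin{lemma}\label{lem:response}
For every $Y\in\cM$ there is a nonnegative quadratic form $Q$ on $\cM$ with the following properties. A dot denotes the derivative at $u=0$ along $Y+uW$, where the scaling is $h(Y+uW)$.
\begin{enumerate}
\item[(i)] We have $Q(W)\leq\|\tilde W\|_2^2$. For nonzero matrices $W_e$ with disjoint supports, $\sum_eQ(W_e)/\|\tilde W_e\|_2^2\leq2N$.
\item[(ii)] We have $\kappa\sum_{i,j}\tilde\Sigma_{ij}(\dot x_i-\dot y_j)^2\leq Q(W)$ and $\|\dot G\|_2^2\leq2\|\tilde W\|_2^2$.
\item[(iii)] We have $\dot\Phi_\lambda=\re\tr(GH(\tilde W))$ and $\ddot\Phi_\lambda=-\re\tr\big(GH(\tilde W)GH(\tilde W)\big)-4Q(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cL(l,k):=\frac14\partial_l\partial_k\mathcal J$, evaluated at $h(Y)$. This form is positive definite, and Lemma \ref{lem:diff} gives
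\begin{equation}\label{stab}
\cL(k,k)\geq\langle D_k,D_k\rangle+\kappa\sum_{i,j}\tilde\Sigma_{ij}(k_i'-k_j'')^2.
\end{equation}
Differentiating $\partial_k\mathcal J=0$ in $u$ and using Lemma \ref{lem:diff} again, we obtain
\begin{equation}\label{linear}
\cL(\dot h,k)=-\langle\tilde W,D_k\rangle\qquad\text{for all }k.
\end{equation}
Let $k_1,\dots,k_{2N}$ be an orthonormal basis for $\cL$, and define
\[
Q(W):=\cL(\dot h,\dot h)=-\langle\tilde W,D_{\dot h}\rangle=\sum_{m=1}^{2N}\langle\tilde W,D_{k_m}\rangle^2.
\]

(i) By \eqref{inner} and \eqref{stab}, $Q(W)=-\langle\tilde W,D_{\dot h}\rangle\leq\|\tilde W\|_2Q(W)^{1/2}$, which is the first claim. The matrices $\tilde W_e$ are orthogonal for the inner product $\re\tr(EE'^*)$. Bessel's inequality, \eqref{inner} and \eqref{stab} give
\[
\sum_e\frac{\langle\tilde W_e,D_{k_m}\rangle^2}{\|\tilde W_e\|_2^2}\leq\|VD_{k_m}U\|_2^2\leq\cL(k_m,k_m)=1.
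\]
Summing over $m$ proves the second claim.

(ii) The first claim is \eqref{stab} for $k=\dot h$. The scaled matrix moves with velocity $E=\tilde W+D_{\dot h}$, and
\[
\langle E,E\rangle=\langle\tilde W,\tilde W\rangle-2Q(W)+\langle D_{\dot h},D_{\dot h}\rangle\leq\|\tilde W\|_2^2.
\]
Since $\dot G=-GH(E)G$ and $GG^*=G^*G=\diag(V,U)$, we have $\|\dot G\|_2^2=2\langle E,E\rangle$.

(iii) At fixed $h$, the function $F$ equals $\re\tr\log(H(\tilde Y)-\ii)$ up to a constant. Its first two derivatives in $u$ are therefore the two traces in the statement. The minimizer is stationary, so its motion does not contribute to $\dot\Phi_\lambda$. By Lemma \ref{lem:diff}, it contributes $4\langle\tilde W,D_{\dot h}\rangle=-4Q(W)$ to $\ddot\Phi_\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key} (ii)]
Let $q_e:=Q(W_e)/\|\tilde W_e\|_2^2\in[0,1]$, with $q_e:=0$ if $W_e=0$. Let $d_i:=\|G_{ii}-\tau(G_{ii})\|_2$. For $e=\{i,j\}$ define
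\[
\cE_e:=\omega_e^2\big(\omega_e+\sqrt{q_e}+\|G_{ij}\|_2+\|G_{ji}\|_2+d_i+d_j\big).
\]

We begin with \eqref{errors}. Since $\|G\|\leq1$, the matrix $(\|G_{ij}\|_2^2)_{i,j}$ has row and column sums at most $2$. We also have $\sum_e\omega_e^4\leq CN\nu$. Lemma \ref{lem:key} (i) gives $\sum_e\omega_e^2\leq CN$ and $\nu\leq C$, and Lemma \ref{lem:response} (i) gives $\sum_eq_e\leq2N$. By the Cauchy--Schwarz inequality, the first four terms of $\cE_e$ contribute at most $CN\nu^{1/2}$ to the sum.

For the last two terms we apply \eqref{variance} to $H(\tilde Y)$. The four matrices $\Gamma_n$ attached to a pair $\{l,m\}$ are supported on the blocks $(l,m)$ and $(m,l)$, and have norm $O(\omega_{\{l,m\}})$. Hence
\[
\sum_id_i^2\leq C\sum_{l,m}\omega_{\{l,m\}}^2\,p_{lm},\qquad p_{lm}:=\sum_i\|G_{il}\|_2^2\|G_{mi}\|_2^2.
\]
As $p_{lm}\leq4$ and $\sum p_{lm}\leq4N$, the Cauchy--Schwarz inequality gives $\sum_id_i^2\leq CN\nu^{1/2}$. The bound on the row and column sums of $\tilde S$ now yields
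\[
\sum_e\omega_e^2(d_i+d_j)\leq C\sum_id_i\leq CN\nu^{1/4}.
\]
This proves \eqref{errors}.

Fix $e$ and let $\varphi(u):=\Phi_\lambda(Y^{(e)}+uW_e)$. We apply Lemma \ref{lem:response} at each $u\in[0,1]$. It gives
\[
\varphi'=\re\tr(GH_e),\qquad\varphi''=B-4Q(W_e),\qquad B:=-\re\tr(GH_eGH_e).
\]
The matrix $H_e$ has at most four nonzero entries, each of norm $O(\omega_e)$. Thus $|\varphi'|\leq C\omega_e$, which proves the bound on $\Delta_e^2$. Also $Q(W_e)\leq C\omega_e^2q_e\leq C\cE_e$.

The entry $(\tilde W_e)_{kl}$ has derivative $(\dot x_k-\dot y_l)(\tilde W_e)_{kl}$. Since $S_{kl}\leq\Sigma_{kl}$, Lemma \ref{lem:response} (ii) gives
\[
\|\dot H_e\|_2\leq CQ(W_e)^{1/2}\leq C\omega_e\sqrt{q_e},\qquad\|\dot G\|_2\leq C\omega_e.
\]
Therefore
\[
|\dot B|\leq2\|\dot G\|_2\|H_eGH_e\|_2+2\|\dot H_e\|_2\|GH_eG\|_2\leq C\omega_e^2(\omega_e+\sqrt{q_e})\leq C\cE_e.
\]
By Taylor's formula,
\[
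\Delta_e=\theta_e\varphi'(0)+\frac{\theta_e^2}2B(0)+O\Big(\int_0^1\cE_e(u)\,\dd u\Big).
\]

It remains to simplify $B(0)$. If $i=j$, then $|B|\leq C\omega_e^2\|G_{ii}\|_2\leq C\cE_e$. If $i\neq j$, then
\[
B=-2\re\tr\big(G_{ii}(H_e)_{ij}G_{jj}(H_e)_{ji}\big)+O\big(\omega_e^2(\|G_{ij}\|_2+\|G_{ji}\|_2)\big).
\]
Replacing $G_{ii},G_{jj}$ by $\tau(G_{ii}),\tau(G_{jj})$ changes this by $O(\omega_e^2(d_i+d_j))$. Taking $u=0$, we arrive at \eqref{expansion}.
\end{proof}

\begin{remark}
Without Lemma \ref{lem:diff}, the right side of \eqref{linear} would only be bounded by $C\|\tilde W\|_2|k|$. The estimates of Lemma \ref{lem:response} would then contain the norm of $\cL^{-1}$, which is not bounded uniformly in $N$ and $\lambda$. The proof above never estimates $\dot h$ itself.
\end{remark}

\appendix
\section{Proof of Lemma \ref{lem:ball}}\label{app:A}

Since $2s<\gamma/2$, it suffices to show that $\P(|\sum_jb_j\zeta_j-u|\leq t)\leq Ct^{\gamma/2}$ for $t\leq1$. If $|b_j|\geq\sqrt t$ for some $j$, this follows by conditioning on the other variables. Suppose then that $|b_j|<\sqrt t$ for all $j$.

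For a real random variable $Z$, let $\mathcal Q(Z,\ell)$ be the largest probability that it assigns to a closed interval of length $\ell$. The Kolmogorov--Rogozin inequality \cite{Rog} states that, for independent $Z_j$ and $0<\ell_j\leq\ell$,
\[
\mathcal Q\Big(\sum_jZ_j,\ell\Big)\leq C\ell\Big(\sum_j\ell_j^2\big(1-\mathcal Q(Z_j,\ell_j)\big)\Big)^{-1/2}.
\]
Let $t_0:=(2K)^{-1/\gamma}$ and $\ell_j:=t_0|b_j|$, discarding the indices with $b_j=0$. A square of side $\ell_j$ contains $b_j\zeta_j$ with probability at most $1/2$. Hence $\mathcal Q(\cdot,\ell_j)\leq3/4$ for the real part or for the imaginary part of $b_j\zeta_j$. One of these alternatives holds on a set of indices carrying at least half of $\sum_j|b_j|^2$. Applying the inequality to that part with $\ell=2\sqrt t$ gives the bound $C\sqrt t$.

\section{Proof of Corollary \ref{cor}}

Fix $z\neq0$ and write $\Psi(t)=\Psi(t,z)$. As a function of $\log t$ it is convex and nondecreasing, with derivative $(1-|z|^2/t)_+$.

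(i) Let $Y=\cX-z$ and $L_\eta:=\tr\log(\eta^2+Y^*Y)$. Define the positive vectors $v,u$ as the diagonals of $\eta\tau((\eta^2+YY^*)^{-1})$ and $\eta\tau((\eta^2+Y^*Y)^{-1})$. Then $\sum_iv_i=\sum_iu_i=\frac12\partial_\eta L_\eta$. With $a:=\eta+Su$ and $b:=\eta+S^{\mathsf T}v$, equation \eqref{mde} gives
\[
v_i=\frac{b_i}{a_ib_i+|z|^2},\qquad u_i=\frac{a_i}{a_ib_i+|z|^2}.
\]
It follows that
\begin{equation}\label{Leta}
L_\eta=\sum_i\log(a_ib_i+|z|^2)-v\cdot Su,
\end{equation}
because both sides have derivative $\sum_i(u_i+v_i)$ and equal $2N\log\eta+o(1)$ as $\eta\to\infty$.

The function
\[
f_\eta(p):=\sum_i\Psi\Big(\frac{\eta+(Sp)_i}{p_i}\Big)+\eta\sum_ip_i
\]
is convex in $(\log p_i)_i$. At $p=u$ the argument of $\Psi$ is $a_ib_i+|z|^2$, and there the derivative of $\Psi$ in $\log t$ equals $a_iv_i=b_iu_i$. Hence
\[
p_j\partial_{p_j}f_\eta\big|_{p=u}=(S^{\mathsf T}v)_ju_j-b_ju_j+\eta u_j=0.
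\]
So $u$ is a minimizer, and \eqref{Leta} gives
\[
\min f_\eta=\sum_i\big(\log(a_ib_i+|z|^2)-a_iv_i+\eta u_i\big)=L_\eta.
\]
Taking the infimum over $\eta>0$ proves \eqref{var}.

(ii) The choice $p_i=\me^{\beta i}$ in \eqref{var} gives $L(\cX-z)\leq N\Psi(r_N^2)$. We claim that, for large $N$,
\begin{equation}\label{lower}
L(\cX-z)\geq N\Psi(r_N^2)-O_z(w).
\end{equation}
If $r_N\leq|z|$, this follows from $\Psi\geq\log|z|^2$. Otherwise $r_N^2>\pi_0$ for large $N$, so $\pi$ charges both positive and negative integers. The infimum defining $r_N$ is then attained at some $\beta$, and $\hat\pi_m:=\pi_m\me^{\beta m}/r_N^2$ is a centered probability measure. It is therefore a convex combination of $\delta_0$ and of centered laws on two points $\{-m',m\}$ with $1\leq m,m'\leq w$.

For such a law, consider the permutation of an interval of $m+m'$ integers which moves the first $m'$ points by $m$ and the others by $-m'$. Add the corresponding permutation matrices over all such intervals in $\{1,\dots,N\}$, and divide by $m+m'$. To $\delta_0$ associate the identity matrix. The convex combination of these matrices is a matrix $\rho$ with
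\[
0\leq\rho_{ij}\leq\hat\pi_{j-i},\qquad\alpha_i:=\sum_j\rho_{ij}=\sum_j\rho_{ji}\leq1,
\]
and $\alpha_i=1$ for all but at most $4w$ indices.

Given $p$, let $t_i:=(Sp)_i/p_i$ and $\hat p_i:=p_i\me^{-\beta i}$. Then $t_i/r_N^2\geq\sum_j\rho_{ij}\hat p_j/\hat p_i$. Jensen's inequality gives
\[
\sum_i\alpha_i\log\frac{t_i}{r_N^2}\geq\sum_i\alpha_i\log\alpha_i+\sum_{i,j}\rho_{ij}\log\frac{\hat p_j}{\hat p_i}\geq-4w,
\]
where terms with $\alpha_i=0$ are omitted and the last sum vanishes. Let $\vartheta:=1-|z|^2/r_N^2\in(0,1)$. Combining $\Psi\geq\log|z|^2$ with the tangent line at $r_N^2$, we get
\[
\Psi(t_i)\geq(1-\alpha_i)\log|z|^2+\alpha_i\Psi(r_N^2)+\vartheta\alpha_i\log(t_i/r_N^2).
\]
Summing over $i$ and using $r_N\leq1$ proves \eqref{lower}.

Thus $L(\cX-z)/N\to\Psi(r^2,z)$ for all $z\neq0$. These functions lie between $\log|z|^2$ and $\Psi(1,z)$, so the convergence holds in $L^1_{\mathrm{loc}}(\C)$. Taking Laplacians and applying Theorem \ref{thm} completes the proof.

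{\small
\begin{thebibliography}{99}
\bibitem{AEK} J. Alt, L. Erd\H os and T. Kr\"uger, \emph{Local inhomogeneous circular law}, Ann. Appl. Probab. 28 (2018).
\bibitem{AO} N. Anari and S. Oveis Gharan, \emph{A generalization of permanent inequalities and applications in counting and optimization}, Adv. Math. 383 (2021).
\bibitem{BBvH} A. Bandeira, M. Boedihardjo and R. van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).
\bibitem{BM} M. Banna and T. Mai, \emph{Berry--Esseen bounds for the multivariate $\mathcal B$-free CLT and operator-valued matrices}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem{Bar} A. Barvinok, \emph{Polynomial time algorithms to approximate permanents and mixed discriminants within a simply exponential factor}, Random Structures Algorithms 14 (1999).
\bibitem{BvH} T. Brailovskaya and R. van Handel, \emph{Universality and sharp matrix concentration inequalities}, Geom. Funct. Anal. 34 (2024).
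\bibitem{Bra} P. Br\"and\'en, \emph{Polynomials with the half-plane property and matroid theory}, Adv. Math. 216 (2007).
\bibitem{Br} L. G. Brown, \emph{Lidskii's theorem in the type II case}, in: Geometric methods in operator algebras (Kyoto, 1983), Longman, 1986.
\bibitem{CHNR} N. Cook, W. Hachem, J. Najim and D. Renfrew, \emph{Non-Hermitian random matrices with a variance profile (I): deterministic equivalents and limiting ESDs}, Electron. J. Probab. 23 (2018).
\bibitem{FK} B. Fuglede and R. Kadison, \emph{Determinant theory in finite factors}, Ann. of Math. 55 (1952).
\bibitem{Gur} L. Gurvits, \emph{Van der Waerden/Schrijver--Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all}, Electron. J. Combin. 15 (2008).
\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. 162 (2005).
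\bibitem{Han1} Y. Han, \emph{The circular law for non-Hermitian random band matrices up to bandwidth $N^{2/3+c}$}, arXiv:2508.18143.
\bibitem{Han2} Y. Han, \emph{The circular law for non-Hermitian random band matrices: optimal bandwidth, periodic profile and discrete law}, arXiv:2609.01295.
\bibitem{HS} Y. Han and Z. Song, \emph{A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices}, arXiv:2611.25547.
\bibitem{HN} N. Hatano and D. Nelson, \emph{Localization transitions in non-Hermitian quantum mechanics}, Phys. Rev. Lett. 77 (1996).
\bibitem{He} Y. He, \emph{Mesoscopic linear statistics of Wigner matrices of mixed symmetry class}, J. Stat. Phys. 175 (2019).
\bibitem{JJLO} V. Jain, I. Jana, K. Luh and S. O'Rourke, \emph{Circular law for random block band matrices with genuinely sublinear bandwidth}, J. Math. Phys. 62 (2021).
\bibitem{LS} E. Lieb and A. Sokal, \emph{A general Lee--Yang theorem for one-component and multicomponent ferromagnets}, Comm. Math. Phys. 80 (1981).
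\bibitem{MS} T. Mai and R. Speicher, \emph{Fuglede--Kadison determinants of matrix-valued semicircular elements}, preprint (2024).
\bibitem{NO} H. Nguyen and S. O'Rourke, \emph{The elliptic law}, Int. Math. Res. Not. (2015).
\bibitem{Rog} B. A. Rogozin, \emph{On the increase of dispersion of sums of independent random variables}, Theory Probab. Appl. 6 (1961).
\bibitem{Sn} P. \'Sniady, \emph{Random regularization of Brown spectral measure}, J. Funct. Anal. 193 (2002).
\bibitem{TV} T. Tao and V. Vu, \emph{Random matrices: universality of ESDs and the circular law}, with an appendix by M. Krishnapur, Ann. Probab. 38 (2010).
\bibitem{Tik} K. Tikhomirov, \emph{On pseudospectrum of inhomogeneous non-Hermitian random matrices}, arXiv:2307.08211.
\bibitem{WSW} H.-Y. Wang, F. Song and Z. Wang, \emph{Amoeba formulation of non-Bloch band theory in arbitrary dimensions}, Phys. Rev. X 14 (2024).
\end{thebibliography}
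}
\end{document}
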